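# The units of complex cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the homotopy type of the spectrum of units of complex cobordism, completed at any prime $p$. For odd $p$ it is the wedge of connective $K$-theory and the fiber of the Todd genus, and the logarithmic operations of all heights $n\ge2$ factor through a single map $\mathrm{gl}_1MU\to MU$. At $p=2$ this formula is false. There the units are characterized by attaching even cells to an explicit spectrum of height one.

## 1. Introduction

A commutative $S$-algebra $R$ represents two cohomology theories. One is $R$ itself. The other is its spectrum of units $\mathrm{gl}_1R$, which carries the obstructions to $R$-orientability and the twists of $R$-cohomology. The two spectra have the same positive homotopy groups, and $H^0(K;\mathrm{gl}_1R)=(R^0K)^\times$. As Rezk points out [Re, §2], no general description of $H^q(K;\mathrm{gl}_1R)$ in terms of $R$ is available in other degrees.

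In this paper we find one for the universal complex oriented theory $MU$. We first recall some background. Throughout, spectra are completed at a prime $p$.

### 1.1. Known spectra of units

Sullivan split the space $SL_1S$ into the image and the cokernel of $J$. At odd primes, Tornehave and May made this an infinite loop splitting by means of an exponential map [May, VIII]; see also [MP]. The units of $K$-theory are described by the theorem of Adams and Priddy [AP]. Ando, Hopkins and Rezk [AHR] analyzed the units of $tmf$ by gluing heights one and two.

More recent work studies maps from particular spectra into the units of spheres and spherical group rings [Car], [CNY], and of Morava $E$-theory [BSY]. For $MU$, Hertl [He] showed that every map $K(\mathbb Z,3)\to BGL_1MU$ is trivial on homotopy groups. We know of no earlier description of the spectrum $\mathrm{gl}_1MU$ at any prime.

### 1.2. Logarithms

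For each $n\geq1$, the Bousfield–Kuhn functor provides a natural $K(n)$-equivalence
$$\ell_n\colon \mathrm{gl}_1R\to L_{K(n)}R.$$
Rezk [Re] computed it for Morava $E$-theory, as an Euler factor in the Hecke operators. These maps identify each chromatic layer of $\mathrm{gl}_1R$, but they do not say how the layers are attached. For $MU$ there are infinitely many layers.

Let $L$ denote Bousfield localization with respect to $\bigvee_{n\ge2}K(n)$. The words *local* and *acyclic* will always refer to $L$.

### 1.3. The units at odd primes

Let $I$ be the fiber of the Todd orientation $MU\to ku$.

**1.4. Theorem.** *For odd $p$ there is an equivalence of spectra*
$$\mathrm{gl}_1MU\;\simeq\; ku\vee I.$$
*The resulting map $\ell_\infty\colon \mathrm{gl}_1MU\to I\to MU$ is the $L$-localization of $\mathrm{gl}_1MU$. In particular, every $\ell_n$ with $n\ge2$ factors uniquely through $\ell_\infty$.*

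Thus $MU$ is an extension of $ku$ by $I$, and its spectrum of units is the split extension. The equivalence depends on choices.

**1.5. Corollary.** *For odd $p$, the spectrum $\mathrm{gl}_1MU$ admits an $MU$-module structure. For all $q$ there are isomorphisms, natural in the space or spectrum $K$,*
$$H^q(K;\mathrm{gl}_1MU)\cong ku^q(K)\oplus I^q(K).$$
*If $K$ has torsion-free homology of finite type, the last summand is the kernel of $MU^qK\to ku^qK$.*

### 1.6. The units at all primes

Let $j=\tau_{\ge0}L_{K(1)}S$ and $u=\tau_{\ge0}\Sigma^{-1}KU$. Let $\epsilon\in\pi_0j$ be the element of order two if $p=2$, and put $\epsilon=0$ otherwise.

Realification $r$ and the usual boundary map $\partial\colon\Sigma^{-1}KO\to L_{K(1)}S$ give a map of $j$-modules $\partial r\colon u\to j$. Define
$$F=\operatorname{cofiber}(\partial r\colon u\to j),\qquad T=\operatorname{fiber}(\epsilon\colon F\to F).$$

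**1.7. Theorem.** *Let $p$ be any prime.*

*(a) The fiber of $\mathrm{gl}_1MU\to L\,\mathrm{gl}_1MU$ is $T$. The spectrum $L\,\mathrm{gl}_1MU$ has even cells, and has the same Betti numbers as $MU$.*

*(b) This determines $\mathrm{gl}_1MU$. Namely, let $X$ be a spectrum of finite type whose homotopy groups lie in even degrees and have the same ranks as those of $MU$. If $T\to X$ is a map whose cofiber has even cells, then $X\simeq\mathrm{gl}_1MU$ under $T$.*

*(c) If $p=2$, then $\pi_1L\,\mathrm{gl}_1MU\neq0$. In particular $L\,\mathrm{gl}_1MU\not\simeq MU$.*

### 1.8. Structure of the proof

On constants, the Euler factor for $\ell_n$ with $n\ge2$ is divisible by $1-\sigma$, where $\sigma$ is Frobenius. This operator vanishes on $\mathbb Z_p$, but it is surjective on the Witt vectors of $\overline{\mathbb F}_p$. So we extend scalars, and take $\sigma$-fixed points at the end.

*First part.* We regard $MU$ as a bar construction on the group rings $S[U^m]$. After extending scalars, we describe the units of each term by exponential maps (§§3–5).

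*Second part.* One face map of the bar construction is twisted by $J$, and need not commute with these exponentials. Because the homology of $U$ is torsion-free, its effect on homology can still be read off rationally (§6). This proves (1.7)(a). A uniqueness principle for spectra with even homotopy (§2) then gives the homotopy type.

### 1.9. Conventions

We work in the $\infty$-category of spectra. Wedges, smash products, homology $H_*X=\pi_*(H\mathbb Z\wedge X)$ and $\mathrm{gl}_1$ are all $p$-completed. If $X$ is bounded below, then $\pi_*X[1/p]=H_*X[1/p]$.

A spectrum is *$n$-connective* if $\pi_i=0$ for $i<n$. A bounded below spectrum has *finite type* if its homotopy groups are finitely generated over $\mathbb Z_p$. It has *even cells* if its mod $p$ homology lies in even degrees.

Put $k=\overline{\mathbb F}_p$ and $W=W(k)$. Fix a basis $B$ of $k$ over $\mathbb F_p$. Let $S_W$ be the spherical Witt vectors [Lu, 5.2.7], with Frobenius automorphism $\sigma$. As a spectrum, $S_W$ is $\bigvee_BS$. We write $R_W=R\wedge S_W$.

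If $R$ is connective and $\pi_0R$ is $\mathbb Z_p$ or $W$, then completion removes only the roots of unity of order prime to $p$ from its units. Thus $\pi_0\mathrm{gl}_1R=1+p\,\pi_0R$.

## 2. Spectra with even cells

If $Q$ has even cells and $X$ has even homotopy, then $[\Sigma^{-1}Q,X]=0$ by obstruction theory. We use this repeatedly. The arguments in this section are in the spirit of Priddy's construction of $BP$ [Pr].

**2.1. Lemma.** *Every spectrum of finite type with even cells is local. So is $S_W$.*

*Proof.* Hovey [Ho, §4] proved that $BP$ is a retract of $\prod_iL_{K(n_i)}BP$ for any infinite sequence of heights. Hence $BP$ and $MU$ are local. A spectrum of finite type with even cells is the limit of its $MU$-based Adams tower, whose layers are products of suspensions of $MU$. So it is local.

The inclusion $W\cong(\bigoplus_B\mathbb Z_p)^\wedge_p\to\prod_B\mathbb Z_p$ is injective mod $p$, so it splits. Therefore $S_W$ is a retract of the Moore spectrum $\prod_BS$. ∎

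**2.2. Lemma.** *A spectrum $P$ of finite type with even cells and even homotopy is a wedge of suspensions of $BP$.*

*Proof.* A bottom cell $S^d\to P$ extends over $\Sigma^dBP$, and a dual cohomology class lifts to $P\to\Sigma^dBP$. The composite self-map of $\Sigma^dBP$ is an equivalence, because $H^*(BP;\mathbb F_p)$ is cyclic over the Steenrod algebra. Split off this summand and repeat. ∎

**2.3. Proposition.** *Let $T$, $X$, $X'$ have finite type. Suppose that $X$ and $X'$ have even homotopy groups of equal ranks, and that the cofibers of $T\to X$ and $T\to X'$ have even cells. Then $X\simeq X'$ under $T$.*

*Proof.* There are maps $f\colon X\to X'$ and $g\colon X'\to X$ under $T$. Sets of homotopy classes between spectra of finite type are profinite, and composition is continuous. So $(gf)^{n!}$ and $(fg)^{n!}$ converge to idempotents $e$ and $e'$ under $T$, and $f$ induces an equivalence $eX\simeq e'X'$.

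The map $1-e$ vanishes on $T$. Hence $(1-e)X$ is a retract of the cofiber of $T\to X$. By (2.2) it is a wedge of suspensions of $BP$, and so is $(1-e')X'$. These two wedges have homotopy groups of equal ranks, so they are equivalent. The maps from $T$ to both are null. ∎

## 3. The logarithm on Burnside rings

The map $\log\colon1+pW\to pW$ is surjective. At $p=2$ this follows from $\log(1+2b)\equiv2(b+b^2)\bmod4$ and $\log(1+4W)=4W$. Its kernel $\mu$ is $\{\pm1\}$ for $p=2$, and is trivial otherwise. Hence
$$\lambda=(1-\sigma/p)\log\colon\ 1+pW\to W$$
is surjective, with kernel $\mu$.

Let $V$ be an elementary abelian $p$-group, with Burnside ring $A(V)$. The Segal conjecture [Ca] gives $S^0(BV)=A(V)\otimes\mathbb Z_p$. Passing to products and retracts as in (2.1), we get
$$S_W^0(BV)=A(V)\otimes W.$$
An element $a$ of this ring is determined by its *marks* $a_H\in W$, which count fixed points of subgroups $H\subseteq V$. All marks of $a$ are congruent mod $p$.

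Let $E$ be the Morava $E$-theory over $k$ of a height $n$ formal group defined over $\mathbb F_p$. It is an $S_W$-algebra. Put $\Lambda=\mathbb Z_p^n$. A homomorphism $\alpha\colon\Lambda\to V$ gives a character $\chi_\alpha\colon E^0BV\to D$, where $D$ is the ring of level structures [Re, §10].

**3.1. Proposition.** *If $a\in A(V)\otimes W$ has marks in $1+pW$, then*
$$\chi_\alpha(\ell_na)=\sum_{i=0}^n(-1)^ip^{\binom i2-i}\sum_{\substack{p\Lambda\subseteq\Lambda'\subseteq\Lambda\\ [\Lambda:\Lambda']=p^i}}\sigma^i\log a_{\alpha(\Lambda')}.$$

*Proof.* Let $\psi_{\Lambda'}$ be the power operation associated to the $\Lambda$-set $\Lambda/\Lambda'$. By [Re, Theorem 1.11], $p\,\ell_na$ is the logarithm of
$$\prod_{\Lambda'}\psi_{\Lambda'}(a)^{(-1)^ip^{(i-1)(i-2)/2}}.$$
So it suffices to show that $\chi_\alpha\psi_{\Lambda'}(a)=\sigma^ia_{\alpha(\Lambda')}$. Both sides are ring homomorphisms in $a$.

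On $W$, both reduce to $x\mapsto x^{p^i}$ modulo the maximal ideal of $D$. They therefore agree on Teichmüller representatives, and so on $W$.

If $a$ is a finite $V$-set $N$, its $m$th total power is the $\Sigma_m\times V$-set $N^m$. The character of a finite set counts fixed points [Re, §11]. The fixed points of $\Lambda$ on $N^{\Lambda/\Lambda'}$ correspond to those of $\Lambda'$ on $N$. ∎

**3.2. Corollary.** *For $a\in1+pW$, the image of $\ell_na$ in $\pi_0E$ is $\prod_{i=0}^{n-2}(1-p^i\sigma)\,\lambda(a)$.*

*Proof.* Take $V=0$ and apply the Gaussian binomial theorem. ∎

**3.3. Corollary.** *If $a$ is as in (3.1) and $\ell_na=0$ for every $n\ge1$, then all marks of $a$ lie in $\mu$.*

*Proof.* We show that $\log a_H=0$, by induction on $H$. For the trivial subgroup use (3.2) with $n=1$. Otherwise let $n$ be the rank of $H$, and let $\alpha$ map $\Lambda$ onto $H$. Every term of (3.1) with $i>0$ involves a proper subgroup of $H$, and so vanishes. The remaining term is $\log a_H$. ∎

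## 4. The units of the spherical Witt vectors

In this section we treat the bottom term of the bar construction. Put $G=\mathrm{gl}_1S_W$, and let $C$ be the fiber of $G\to LG$.

### 4.1. The image of $J$

Let $g$ be a topological generator of $\mathbb Z_p^\times$ for odd $p$, and put $g=3$ for $p=2$. There is a fiber sequence
$$\Sigma^{-1}KO\xrightarrow{\partial}L_{K(1)}S\to KO\xrightarrow{\psi^g-1}KO.$$
Write $o=\tau_{\ge0}\Sigma^{-1}KO$, and let $J\colon o\to\mathrm{gl}_1S$ be the $J$-homomorphism. We use the following classical facts; see [Ra, §8], [MM, Ch. 5] and [May, V].

1. We have $\pi_0j=\mathbb Z_p\oplus\langle\epsilon\rangle$. For odd $p$, $\pi_1j=0$. For $p=2$, $\epsilon=\partial\eta$, and $\pi_1j$ has $\mathbb F_2$-basis $\eta,\eta\epsilon$.
2. The group $[\Sigma^{-1}KO,L_{K(1)}S]$ is free over $\mathbb Z_p$ on $\partial$, and $[KU,L_{K(1)}S]=0$. Both follow from the fiber sequence, since the operations on $KO$ form a completed group ring of $\mathbb Z_p^\times/\{\pm1\}$.
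3. In degree $d=\max(3,2p-3)$, the map $J$ is onto the nonzero group $\pi_dS=\pi_dj$.
4. (Sullivan.) Let $\mathcal J$ be the fiber of $\psi^g-1$ on the completion of $BSO$. Then $J$ factors as $SO\to\mathcal J\to SL_1S$. The map $\pi_1\mathcal J\to\pi_1S$ is an isomorphism, and so is $\pi_i\mathcal J\to\pi_iS\to\pi_ij$ for $i\ge2$.

The next lemma is essentially known; compare [Cl].

**4.2. Lemma.** *The map $\mathcal J\to\Omega^\infty j$ induced by $\ell_1$ is an isomorphism on $\pi_i$ for $i\ge2$. Moreover $\ell_1J=c\,\partial$ for some $c\in\mathbb Z_p^\times$. In particular, $\ell_1(-1)=\epsilon$ and $\ell_1(\eta)=\eta\epsilon$ when $p=2$.*

*Proof.* The logarithm of $KO$ is an isomorphism on $\pi_i$ for $i\ge2$ [Re, §13]. The ring $L_{K(1)}S$ is the equalizer of $\psi^g$ and the identity, so the five lemma gives the same statement for $L_{K(1)}S$. The first claim now follows from (4). The second follows from (2) and (3). ∎

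### 4.3. An exponential map

The homomorphism $(1-\sigma)\lambda\colon1+pW\to W$ is surjective. Choose a section $a\colon W\to1+pW$, and realize it by a map of spectra
$$e_0\colon S_W\to G.$$
Note that $W=\mathbb Z_p\oplus\lambda a(W)$.

**4.4. Proposition.** *The map $e_0$ gives a splitting $G\simeq C\vee S_W$, and $\pi_0C=\lambda^{-1}(\mathbb Z_p)$. There is a $K(1)$-equivalence $q\colon C\to j$ such that the composite $\mathrm{gl}_1S\to G\to C\to j$ is $\ell_1$.*

*Proof.* Use $2$-periodic Morava $K$-theory over $\mathbb F_p$. The homology of $S_W$ in degree zero is $k$. The Hurewicz map of $L_{K(n)}S_W$ is the composite $\pi_0L_{K(n)}S_W\to\pi_0E\to k$. By (3.2), $\ell_ne_0$ induces the identity of $k$ for all $n\geq2$.

Since $S_W$ is local, $S_W\to G\to LG$ is an equivalence. This gives the splitting. The resulting retraction $\pi_0G\to W$ is $(1-\sigma)\lambda$, because $\ell_2$ factors through $LG$. This gives $\pi_0C$.

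For $n=1$, the same calculation shows that the unit and $\ell_1e_0$ together form a $K(1)$-equivalence $S\vee S_W\to L_{K(1)}S_W$. So the unit identifies $L_{K(1)}S$ with the $K(1)$-localization of $C\simeq\operatorname{cofiber}(e_0)$. Let $q$ be the lift of the localization map to the connective cover. ∎

**4.5. Proposition.** *The map $q$ is an equivalence. Under it, $\sigma$ acts on $j$ as multiplication by $1+\epsilon$.*

*Proof.* *Step 1: components.* Modulo $\epsilon$, the map $\pi_0q$ is induced by $\lambda$. So it is onto $\mathbb Z_p$ with kernel $\mu$. At $p=2$ it sends $-1$ to $\epsilon$, by (4.2). Thus $\pi_0q$ is an isomorphism.

*Step 2: a section on zeroth spaces.* We construct a map $s\colon N\to\Omega^\infty_0C$ such that $qs\colon N\to\Omega^\infty_0j$ is an equivalence. For odd $p$, take $N=\mathcal J$ and use (4.2).

For $p=2$, take $N=\mathcal J\times\mathbb{RP}^\infty$. On the second factor use the unit $1+\omega\kappa\in S_W^0(\mathbb{RP}^\infty)$, projected to $C$. Here $\omega$ is a primitive cube root of unity, and $\kappa$ is the Kahn–Priddy map, which is $\eta$ on the bottom cell.

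Only $\pi_1$ needs checking. The generator of $\pi_1\mathcal J$ goes to $\eta\epsilon$. In $KO_W$-theory we have $\ell_1(1+x)=x-\theta(x)$ when $x^2=0$ [Re, §1.8]. Since $\eta\epsilon$ maps to zero in $KO$, this gives $\theta(\eta)=\eta$. Since $\theta(\omega)=0$, the image of $\ell_1(\omega\eta)$ in $\pi_1KO_W$ is $(\omega-\omega^2)\eta=\eta$. So the second generator goes to $\eta$ modulo $\eta\epsilon$, as required.

Let $C'$ be the fiber of $q$. It is $1$-connective, and $K(n)$-acyclic for every $n\ge1$. We have
$$\Omega^\infty_0C\simeq\Omega^\infty C'\times N,$$
so there is a retraction $\rho\colon\Omega^\infty_0G\to\Omega^\infty C'$.

*Step 3: every map $BV\to\Omega^\infty C'$ is null.* Because of $\rho$, such a map is determined by the corresponding unit $x\in A(V)\otimes W$. All logarithms of $x$ vanish, so its marks lie in $\mu$ by (3.3). For odd $p$ we conclude that $x=1$.

For $p=2$, the coefficients of $x$ lie in $W\cap\mathbb Z[1/2]=\mathbb Z$, so $x\in A(V)^\times$. By Matsuda's theorem [Mat], this group is generated by $-1$ and the elements $1-[V/H]$ with $H$ of index two. These are the equivariant degrees of the antipodal maps of the one-dimensional real representations. So they come from $[BV,O]$ under $J$.

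The unit $x$ restricts to $1$ at a point, so it comes from $[BV,SO]$. It therefore factors through $s$. Since $qx=0$ and $qs$ is an equivalence, the map is null.

*Step 4: $C'$ is contractible.* The space $\Omega^\infty_0G\simeq\Omega^\infty_0S_W$ has the mod $p$ homology of a filtered colimit of finite products of $Q_0S^0$. By the Barratt–Priddy–Quillen theorem, $Q_0S^0$ has the homology of $B\Sigma_\infty$. The mod $p$ cohomology of symmetric groups is detected on elementary abelian subgroups [Qu, §3].

Hence $H_*(\Omega^\infty_0G;\mathbb F_p)$ is spanned by the images of maps from spaces $BV$. By Step 3, the retraction $\rho$ is zero on reduced mod $p$ homology. So $\Omega^\infty C'$ is mod $p$ acyclic, and $C'\simeq0$.

*Step 5: the action of $\sigma$.* We have $[j,j]=\pi_0j$, so it suffices to compute on $\pi_0$. Choose $x$ with $\lambda(x)=1$. Then $\log x=p/(p-1)$, and so $\sigma(x)/x\in\mu$. This settles the case of odd $p$. For $p=2$, we have $\log x=2\notin4\mathbb Z_2=\log\mathbb Z_2^\times$. Hence $\sigma(x)=-x$, and $\sigma=1+\epsilon$. ∎

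## 5. An exponential for group rings

### 5.1. Logarithmic derivatives

For a polynomial $f\in W[z]$ with $f(1)=1$, define $c_r(f)$ by
$$\log f(e^y)=\sum_{r\ge1}c_r(f)\,y^r/r!.$$
These are the Coates–Wiles derivatives of $f$. Put $\delta=z\,d/dz$ and $h=\delta f/f\in W[[z-1]]$. Then $c_r(f)=(\delta^{r-1}h)(1)$, so $c_r(f)\in W$.

**5.2. Lemma.** *For every $b\in k$ there is such a polynomial $f_b$ with $c_1-c_1^p\equiv b$ and $c_r\equiv b\pmod p$ for all $r\ge2$.*

*Proof.* Multiplying $f$ by $1+w(z-1)^r$ adds $r!\,w$ to $c_r$, and fixes $c_i$ for $i<r$. So we may prescribe $c_1,\dots,c_{p-1}$. Choose them to satisfy the stated congruences.

Modulo $p$ we have $\delta^p=\delta$. Jacobson's identity $\delta^pf/f=\delta^{p-1}h+h^p$ therefore gives $\delta^{p-1}h=h-h^p$. Evaluating at $1$ gives $c_p\equiv c_1-c_1^p$. Applying $\delta^{r-1}$ first gives $c_{r+p-1}\equiv c_r$ for $r\ge2$. ∎

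As $b$ runs through $B$, the elements $c_r(f_b)$ reduce to a basis of $k$ if $r\ge2$, and to a basis of $k/\mathbb F_p$ if $r=1$.

### 5.3. The exponential

Let $Y$ be a $1$-connective spectrum. Put $Z=\Omega^\infty Y$ and $R=S_W[Z]$. The augmentation splits the units as
$$\mathrm{gl}_1R\simeq G\vee\widetilde G(Y).$$
Translation by $1$ identifies $\Omega^\infty\widetilde G(Y)$ with $\Omega^\infty(S_W\wedge\Sigma^\infty Z)$.

There is a canonical map $Y\to\widetilde G(Y)$, which on zeroth spaces is the tautological unit $z\in R^0Z$. Write $f_b$ as a polynomial in $z-1$, and choose points of $\Omega^\infty S_W$ representing its coefficients. Then $f_b(z)$ is a based map $Z\to\Omega^\infty\widetilde G(Y)$, natural in $Y$. Let
$$e_b\colon\Sigma^\infty Z\to\widetilde G(Y)$$
be its adjoint.

**5.4. Lemma.** *Let $x_1,\dots,x_r\in\pi_*Y$. After inverting $p$, the map $e_b$ sends the Pontryagin product $x_1\cdots x_r$ to $c_r(f_b)\,x_1\cdots x_r\in\pi_*R[1/p]$.*

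*Proof.* Let $K=\prod S^{|x_i|}\to Z$ be the sum of the $x_i$. It sends the fundamental class $[K]$ to $x_1\cdots x_r$.

The rational logarithm is a map of spectra $\tau_{\geq1}\mathrm{gl}_1R\to R[1/p]$. It is the identity on homotopy groups and the usual series on cohomology [Re, §2]. So we must evaluate $\log f_b(z)$ on $[K]$.

On $K$ we have $z=\prod(1+t_ix_i)=e^y$, where the $t_i$ are the cohomology generators and $y=\sum t_ix_i$. The class $y^s/s!$ evaluates to zero on $[K]$ unless $s=r$. In that case it has the same value as $z$, namely $x_1\cdots x_r$. ∎

**5.5. Proposition.** *The canonical map and the maps $e_b$ form an equivalence*
$$Y\vee\bigvee_{b\in B}\Sigma^\infty Z\to\widetilde G(Y).$$

*Proof.* Let $\Phi(Y)$ be the smash product of the cofiber with $H\mathbb F_p$. Completion does not affect $\Phi$. On connective spectra, $\Omega^\infty$ preserves sifted colimits and detects equivalences. Hence $\Phi$ preserves sifted colimits.

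It therefore suffices to treat finite wedges of circles. Equivalently, we must show that every cross effect $\Phi_r(S^1,\dots,S^1)$ vanishes.

The $r$th cross effect of $\Sigma^\infty\Omega^\infty$ is $\Sigma^\infty Z_1\wedge\dots\wedge Z_r$. That of $\widetilde G$ is a connective spectrum with zeroth space $\Omega^\infty(S_W\wedge Z_1\wedge\dots\wedge Z_r)$. In particular, $\Phi_r(S^1,\dots,S^1)$ is $r$-connective.

Now evaluate on spheres $S^N$ with $N$ large. The reduced homology of $QS^N$ below degree $2N$ is that of $S^N$. An $rN$-connective spectrum and its zeroth space have the same reduced homology below degree $2rN$. So below degree $rN+N$, the cross effects of the source and the target have mod $p$ homology only in degree $rN$.

In that degree the target has homology $k$. By (5.4), the generators of the source map to the $c_r(f_b)$, together with $1$ if $r=1$. These form a basis. Therefore
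$$\Phi_r(S^N,\dots,S^N)\ \text{ is }(rN+N)\text{-connective.}\tag{5.6}$$

Suppose that some $\Phi_r(S^1,\dots,S^1)$ is nonzero. Let $d$ be the least degree in which any of these spectra has homotopy. Let $r$ be the largest index for which $\pi_d\ne0$; it exists by the connectivity estimate.

The bar construction for suspension gives a filtration of $\Phi_s(\Sigma Y_1,Y_2,\dots,Y_s)$ with quotients
$$\Sigma^m\Phi_{s+m-1}(Y_1,\dots,Y_1,Y_2,\dots,Y_s),\qquad m\ge1.$$
By induction on $|a|=\sum a_i$, the spectrum $\Phi_s(S^{1+a_1},\dots,S^{1+a_s})$ is $(d+|a|)$-connective, and is $(d+|a|+1)$-connective if $s>r$.

For $s=r$, the quotients with $m\ge2$ begin at least two degrees above the quotient with $m=1$. So suspension preserves the lowest homotopy group of $\Phi_r$. Thus
$$\pi_{d+r(N-1)}\Phi_r(S^N,\dots,S^N)\ne0$$
for all $N$. This contradicts (5.6). ∎

## 6. The units of the bar construction

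### 6.1. Three simplicial spectra

The complex $J$-homomorphism $Jr\colon u\to\mathrm{gl}_1S$ is adjoint to a ring map $S[U]\to S$. The ring $MU$ is the pushout of this map and the augmentation [ABGHR]. Hence $MU_W$ is the realization of a bar construction $R_\bullet$ with $R_m=S_W[U^m]$.

The simplicial ring $\pi_0R_\bullet$ is constant, and $\Omega^\infty$ preserves realizations of connective spectra. So
$$\mathrm{gl}_1MU_W\simeq|\mathrm{gl}_1R_\bullet|.$$

Since $u$ is acyclic, $\mathrm{Map}(u,C)\to\mathrm{Map}(u,G)$ is an equivalence. So $Jr$ lifts $\sigma$-equivariantly to $C$, with $\sigma$ acting trivially on $u$. We obtain an equivariant map of diagrams
$$(C\leftarrow u\to0)\longrightarrow\mathrm{gl}_1\big(S_W\leftarrow S_W[U]\to S_W\big).$$
It induces a map of bar constructions $F_\bullet\to\mathrm{gl}_1R_\bullet$, where $F_m=C\vee u^{\vee m}$. Let $P_\bullet$ be the cofiber. By (4.4) and (5.5),
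$$P_m\simeq S_W\vee\bigvee_B\Sigma^\infty U^m.\tag{6.2}$$

**6.3. Lemma.** *There is an equivalence $|F_\bullet|\simeq F$ under which $\sigma$ is homotopic to $1+\epsilon$.*

*Proof.* By (4.2) and (4.5), the arrow $u\to C$ is equivalent to $\partial r\colon u\to j$. Its cofiber is $|F_\bullet|$.

We have $[\Sigma u,j]=[KU,L_{K(1)}S]=0$. So an endomorphism of this arrow is determined up to homotopy by its two components. Both $\sigma$ and multiplication by $1+\epsilon$ are the identity on $u$ and $1+\epsilon$ on $j$. ∎

Let $Q_\bullet$ be the fiber of $\sigma-1$ on $P_\bullet$, and put $Q=|Q_\bullet|$.

**6.4. Proposition.** *The spectrum $Q$ has even cells, and has the same Betti numbers as $MU$.*

*Proof.* The algebra $H_*(U^m)$ is exterior on primitive classes, which are rationally spherical. Let $\Lambda^r_m$ be its summand of word length $r$. Using $\lambda$ in degree zero, we have a $\sigma$-equivariant identification
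$$\pi_*\mathrm{gl}_1R_m[1/p]=\bigoplus_{r\ge0}W[1/p]\otimes\Lambda^r_m.$$

The ring map $S[U]\to S$ adjoint to $Jr$ agrees with the augmentation on rational homotopy. So the simplicial structure here is that of the ordinary bar construction $H_*(U^\bullet)$. In particular it preserves $r$. The subgroup $\pi_*F_m[1/p]$ is $\mathbb Q_p\otimes(\Lambda^0_m\oplus\Lambda^1_m)$.

By (6.2), $H_*P_m$ is torsion-free, so it embeds in $\pi_*P_m[1/p]$. Its image is computed by (4.4) for $r=0$, and by (5.2) and (5.4) for $r\geq1$. We obtain an equivariant isomorphism of simplicial graded groups
$$H_*P_\bullet\cong\bigoplus_{r\ge0}M_r\otimes\Lambda^r_\bullet,\qquad M_r=\begin{cases}W/\mathbb Z_p&r\le1,\\ W&r\ge2.\end{cases}$$

The map $\sigma-1$ identifies $W/\mathbb Z_p$ equivariantly with $W$. So on every $M_r$, the operator $\sigma-1$ is surjective with kernel isomorphic to $\mathbb Z_p$. Therefore $H_*Q_\bullet\cong H_*(U^\bullet)$ as simplicial graded groups.

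The skeletal spectral sequence for $H_*Q$ now has
$$E^2=\operatorname{Tor}^{H_*U}(\mathbb Z_p,\mathbb Z_p).$$
This is a divided power algebra on classes of total degrees $2,4,6,\dots$. It is free and even, so the spectral sequence collapses. Its ranks are those of $H_*MU$. ∎

### 6.5. Proof of the main theorems

*Proof of (1.7).* The map $\sigma-1$ is surjective on $\pi_*\mathrm{gl}_1MU_W$, with kernel $\pi_*\mathrm{gl}_1MU$. So its fiber is $\mathrm{gl}_1MU$. Take fibers of $\sigma-1$ in the sequence
$$|F_\bullet|\to\mathrm{gl}_1MU_W\to|P_\bullet|.$$
By (6.3), this gives a cofiber sequence
$$T\to\mathrm{gl}_1MU\to Q.$$
The spectrum $T$ is acyclic, because $j$ and $u$ are. The spectrum $Q$ is local, by (6.4) and (2.1). This proves (a). Part (b) follows from (2.3), since $\mathrm{gl}_1MU$ has even homotopy groups of the same ranks as $MU$.

Now let $p=2$. The map $\partial r$ sends the generator of $\pi_1u$ to $\eta\epsilon$. So $\pi_1F=\mathbb Z/2$, and $\epsilon$ acts on it by zero. The boundary map therefore embeds this group in $\pi_0T$. Its map to $\pi_0\mathrm{gl}_1MU$ factors through $\pi_1\mathrm{gl}_1MU_W=0$. Hence $\pi_1Q\ne0$, which proves (c). ∎

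*Proof of (1.4).* Let $p$ be odd. Then $L_{K(1)}S$ is also the fiber of $\psi^g-1$ on $KU$, and $\partial r$ is twice the boundary map of that sequence. Since $\pi_0j\to\pi_0KU$ is onto, passing to connective covers gives $F\simeq ku$. As $\epsilon=0$, we get
$$T\simeq ku\vee\Sigma^{-1}ku.$$

Map $T$ to $ku\vee I$ by the identity of $ku$ and the boundary map $\Sigma^{-1}ku\to I$. The cofiber is $MU$. The Todd orientation is surjective on homotopy, so $ku\vee I$ has even homotopy groups of the same ranks as $MU$.

By (1.7)(b), $ku\vee I\simeq\mathrm{gl}_1MU$ under $T$. Taking cofibers identifies $\ell_\infty$ with the localization map. ∎

*Proof of (1.5).* The Todd orientation is a map of $MU$-modules, so $ku\vee I$ is an $MU$-module. If $K$ has torsion-free homology of finite type, the Atiyah–Hirzebruch spectral sequences for $MU^*K$ and $ku^*K$ collapse. So $MU^*K\to ku^*K$ is surjective. ∎

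**6.6. Remark.** At odd primes, the same proof applies with $SO$ in place of $U$. Its homology is again exterior on primitive classes, and $F$ becomes the cofiber $ko$ of $\partial\colon o\to j$. The result is
$$\mathrm{gl}_1MSO\simeq ko\vee\operatorname{fiber}(\hat A\colon MSO\to ko).$$
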